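\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Singular Characteristics and Isometric Embeddings]
{Singular Characteristics, Nonsolvability,\\
and Local Rigidity of Isometric Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that singular points of the characteristic
variety obstruct the linear theory of isometric embeddings of
$n$-manifolds into $\mathbb R^{n(n+1)/2}$. For every $n\ge5$ we
exhibit an open set of nondegenerate embeddings at which the
linearized system is nowhere locally solvable. There is no such set
for $n\le4$. A generic member of this set is infinitesimally rigid
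on every connected open subset. The proofs rest on a Poisson bracket
condition at the points where the principal symbol has corank two.
\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}

Let $(M^n,g)$ be a smooth Riemannian manifold and put $N=n(n+1)/2$.
In local coordinates, a map $u$ into $\mathbb R^N$ is isometric
precisely when
\begin{equation}\label{1.1}
\partial_ju\cdot\partial_ku=g_{jk}\quad\text{for }1\le j,k\le n.
\end{equation}
For this value of $N$ there are as many unknowns as equations, and
Janet \cite{Janet} and Cartan \cite{Cartan} proved that (\ref{1.1})
has local solutions whenever $g$ is analytic. For smooth metrics the
standard tool is the Nash--Moser theorem. It requires solutions $v$
of the linearized system
\begin{equation}\label{1.2}
\partial_ju\cdot\partial_kv+\partial_ku\cdot\partial_jv=f_{jk}
\quad\text{for }1\le j,k\le n,
\end{equation}
for all $u$ near an approximate solution.

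For $n=2$ the type of (\ref{1.2}) is governed by the Gauss
curvature. We refer to \cite{HanHong} for existence results, and to
the recent preprint \cite{OpenAI} for a smooth metric with no smooth
local isometric immersion into $\mathbb R^3$. Bryant, Griffiths and
Yang \cite{BGY} reduced (\ref{1.2}) to an $n\times n$ system. They
found that for $n=3,4$ a generic second fundamental form has a smooth
characteristic variety, so that the system is of real principal type
and is locally solvable \cite{DH}. Local embedding theorems in these
dimensions were obtained in \cite{BGY}, by Nakamura and Maeda
\cite{NM}, by Goodman and Yang \cite{GY}, and by Chen, Clelland,
Slemrod, Wang and Yang \cite{CCSWY}. Long \cite{Long} has recently
treated every smooth metric in dimension four, and refers to Yang and
Wang \cite{YW} for smooth local embeddings when $n\ge5$.

In higher dimensions the characteristic variety acquires singular
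points. This was shown in \cite{BGY} for $n=6,10,14,\ldots$. Han and
Khuri \cite{HK} described the second fundamental form by a collection
of parameters $\mathbf c$, and found singular points for every
$n\ge5$ when $\mathbf c$ is small and generic. They closed their
paper with the problem of an existence theory for the linearized
system in this situation, expressing the belief that symmetrizers
should exist when the geometry of the singular set is simple.

We will show that no general existence theory is possible, in any
dimension $n\ge5$, even when the singular points are as simple as
they can be. Although (\ref{1.2}) has real coefficients, it can
behave like Lewy's equation \cite{Lewy}, and this behavior survives
perturbation of $u$.

To state the result, we write embeddings of a ball
$B\subset\mathbb R^n$ as graphs
$$u(x)=(x,w(x)),\qquad w\in C^\infty(\overline B,\mathbb R^{N-n}).$$
Such an embedding is {\it nondegenerate} if its second fundamental
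form spans the normal space at each point. A solution of (\ref{1.2})
with $f=0$ is an {\it infinitesimal bending}. It is {\it trivial} if
$v=Ku+b$ for a constant skew-symmetric matrix $K$ and a constant
vector $b$.

\begin{theorem}\label{thm-main}
For any $n\ge5$ there exist a ball $B\subset\mathbb R^n$ and a
nonempty set $\mathcal U\subset C^\infty(\overline B,\mathbb R^{N-n})$,
open in the $C^4$ topology and consisting of nondegenerate
embeddings, with the following properties.

{\rm(i)} Let $w\in\mathcal U$. For all smooth $f$ on $\overline B$
outside a meager set, (\ref{1.2}) has no distribution solution on any
nonempty open subset of $B$.

{\rm(ii)} Let $w\in\mathcal U$ and $g=du\cdot du$. For any ball
$\Omega\subset B$, any integer $k\ge0$, and any $\sigma>1/2$, there
are smooth metrics $\tilde g\ne g$, arbitrarily close to $g$ in
$C^k$, such that every $C^1$ isometric immersion $\tilde u$ of
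$(\Omega,\tilde g)$ into $\mathbb R^N$ satisfies
$$\|d\tilde u-du\|_{L^2(\Omega)}\ge\|\tilde g-g\|_{C^k}^{\sigma}.$$

{\rm(iii)} For all $w\in\mathcal U$ outside a meager set, every $C^3$
infinitesimal bending of $u$ on a connected open subset of $B$ is
trivial.
\end{theorem}

Meager sets are always understood in the $C^\infty$ topology. The
bound $n\ge5$ is sharp: by the results quoted above, for $n\le4$
every nonempty open set of embeddings contains one for which
(\ref{1.2}) is solvable near some point. Part (ii) concerns the
nonlinear system. It excludes a Lipschitz dependence of the embedding
on the metric, however many derivatives are lost. In part (iii) an
exceptional set is unavoidable, since an analytic member of
$\mathcal U$ has an infinite dimensional space of local bendings by
the Cauchy--Kovalevskaya theorem. Local rigidity is familiar in small
codimension, where (\ref{1.1}) is overdetermined \cite{BBG}. Here it
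occurs for the determined system.

Our second result says that the obstruction is present at every
singular point of the simplest kind. The terminology is explained in
Section \ref{sec-system}.

\begin{theorem}\label{thm-any}
Suppose that the characteristic variety of a nondegenerate second
fundamental form has a transversal double point. Then {\rm(i)} and
{\rm(ii)} hold for some ball $B$ about the origin and some $C^4$ open
set $\mathcal U$, containing an embedding with this second
fundamental form at the origin.
\end{theorem}

This applies to the small generic parameters of \cite{HK}, for which
we obtain (iii) as well. (See Theorems \ref{thm-small} and
\ref{thm-rigid}.) For these same parameters, a quadratic $w$ leads to
a system with constant coefficients and nonzero determinant, which is
solvable. Hence the characteristic variety at a point does not
determine solvability. The obstruction lies in certain Poisson
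brackets, which involve third derivatives of $u$. The bracket
condition, given in Theorem \ref{thm-criterion}, also yields an
explicit cubic embedding of $\mathbb R^3$ into $\mathbb R^6$ for
which (\ref{1.2}) is not solvable at the origin.

We should point out what is not proved here. These theorems do not
produce a metric without a local isometric embedding, and they do not
address global existence in $\mathbb R^N$. Nor do we claim that the
bracket condition is the only obstruction to solving (\ref{1.2}).

Several of the ideas we use are classical. The passage from
approximate solutions of the adjoint system to nonsolvability is due
to H\"ormander \cite{Hormander}. The reduction to a harmonic
oscillator at a symplectic double characteristic follows Sj\"ostrand
\cite{Sjostrand} and Boutet de Monvel \cite{Boutet}. The idea of
perturbing a nonsolvable operator in order to destroy its homogeneous
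solutions is due to Nirenberg \cite{Nirenberg}, and its Baire
category form to Jacobowitz and Treves \cite{JT}. The normalization
of the system and the location of double points for small parameters
are taken from \cite{HK}. A square root bound resembling (ii) was
noted in \cite{Long} near affine embeddings, where the second
fundamental form vanishes.

The paper is arranged as follows. In Section \ref{sec-system} we
recall the $n\times n$ system and introduce the brackets. In Section
\ref{sec-approx} we construct approximate solutions of the adjoint
system and derive the criterion for nonsolvability. In Section
\ref{sec-high} we verify this criterion for $n\ge5$. Finally, Section
\ref{sec-rigid} is devoted to infinitesimal rigidity, and completes
the proof of Theorem \ref{thm-main}.

\section{The Linearized System and Its Double Points}\label{sec-system}

In this section we fix notation and attach a numerical invariant to
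certain singular points of the characteristic variety. For symmetric
matrices we write $Q:E=\sum_{j,k}Q^{jk}E_{jk}$. This pairing and the
dot product are extended complex bilinearly.

The graph $u=(x,w)$ is nondegenerate exactly when the Hessians
$D^2w^\mu$, $1\le\mu\le N-n$, are linearly independent. Working
locally, we fix constant symmetric matrices $E_1,\ldots,E_n$ which
complete these Hessians to a basis. Define symmetric matrices
$c_i=(c_i^{jk}(x))$, $1\le i\le n$, by
\begin{equation}\label{2.1}
c_i:D^2w^\mu=0,\qquad c_i:E_l=\delta_{il}.
\end{equation}
They are rational functions of $D^2w$. With $V_j=\partial_ju\cdot v$,
equation (\ref{1.2}) reads
$$\partial_jV_k+\partial_kV_j-2\partial_{jk}u\cdot v=f_{jk}.$$
Pairing with $c_i$ removes the last term on the left, and leaves the
equivalent system of \cite{BGY} and \cite{HK},
$$\sum_{j,k}c_i^{jk}\partial_kV_j=\frac12\,c_i:f\quad\text{for }1\le i\le n.$$
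Its {\it principal symbol} is the matrix $P(x,\xi)$ with entries
$$P_{ij}(x,\xi)=\sum_kc_i^{jk}(x)\xi_k.$$
The {\it characteristic variety} is the set of $\xi\ne0$ with
$\det P=0$. When $E_l=e_l\otimes e_l$ we have $c_i^{jj}=\delta_{ij}$,
and the remaining entries $\mathbf c=\{c_i^{jk}\}_{j\ne k}$ are the
parameters of \cite{HK}.

We will work mainly with the adjoint system. For a smooth compactly
supported function $\varphi$ with values in $\mathbb C^n$, set
$$T=T_\varphi=\sum_i\varphi_ic_i,\qquad(\Div T)_j=\sum_k\partial_kT^{jk}.$$
Since $T:D^2u=0$, an integration by parts gives
\begin{equation}\label{2.2}
\int\sum_{j,k}T^{jk}\,\partial_ju\cdot\partial_kv
=-\int\sum_j(\Div T)_j\,\partial_ju\cdot v
\end{equation}
for any distribution $v$ defined near the support of $\varphi$.

We call $(x_0,\xi_0)$ a {\it double point} if $\xi_0\neq0$ and
$P(x_0,\xi_0)$ has rank $n-2$. Let $\ell_1,\ell_2$ be a real basis of
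the kernel of this matrix, and let $m_1,m_2$ be a real basis of the
kernel of its transpose, which we call the {\it cokernel}. Put
$$p_{\alpha\beta}(x,\xi)=m_\alpha\cdot P(x,\xi)\ell_\beta
\quad\text{for }\alpha,\beta=1,2.$$
The double point is {\it transversal} if the four vectors
$\partial_\xi p_{\alpha\beta}(x_0,\xi_0)$ are linearly independent.
These vectors are orthogonal to $\xi_0$, so this requires $n\ge5$.

Let $\{p,q\}=\partial_\xi p\cdot\partial_xq-\partial_xp\cdot\partial_\xi q$,
and let $J$ be the skew-symmetric $2\times2$ matrix with $J_{12}=1$.
There are unique symmetric $2\times2$ matrices $X$ and $Y$ such that,
at the double point,
\begin{equation}\label{2.3}
\{p_{\alpha\beta},p_{\gamma\delta}\}
=X_{\alpha\gamma}J_{\beta\delta}+J_{\alpha\gamma}Y_{\beta\delta}.
\end{equation}
Explicitly,
\begin{align*}
X_{11}&=\{p_{11},p_{12}\},&X_{22}&=\{p_{21},p_{22}\},&Y_{12}+X_{12}&=\{p_{11},p_{22}\},\\
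Y_{11}&=\{p_{11},p_{21}\},&Y_{22}&=\{p_{12},p_{22}\},&Y_{12}-X_{12}&=\{p_{12},p_{21}\}.
\end{align*}
If the basis $m_1,m_2$ is changed by a matrix $R$, then $(X,Y)$
becomes $(RXR^T,(\det R)Y)$. A change of $\ell_1,\ell_2$ acts in the
same way, with the roles of $X$ and $Y$ reversed. In both cases the
two determinants are multiplied by the same positive number. We may
therefore call the double point {\it elliptic} if
\begin{equation}\label{2.4}
\det Y>\det X>0,
\end{equation}
and define in this case
$$\kappa=\sqrt{\det X/\det Y}\in(0,1).$$

To describe the nearby double points, multiply $P$ on both sides by
constant invertible matrices so that it takes the block form
$$\begin{pmatrix}P'&P''\\P'''&P''''\end{pmatrix},\qquad P'=(p_{\alpha\beta}),$$
where at $(x_0,\xi_0)$ the last block is invertible and the others
vanish. The nearby double points are the zeros of the Schur
complement
\begin{equation}\label{2.5}
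S=P'-P''(P'''')^{-1}P'''.
\end{equation}
At each zero, the rows of $(I,-P''(P'''')^{-1})$ form a basis of the
cokernel, there is a similar basis of the kernel, and with these
bases $dp_{\alpha\beta}=dS_{\alpha\beta}$. Thus $X$ and $Y$ may be
computed from the brackets of the entries of $S$.

Near a transversal double point, $\{S=0\}$ is a manifold of
codimension four which submerses onto $x$-space. If the point is also
elliptic, then $\kappa$ is a smooth function on this manifold. We
will say that a double point is {\it good} if it is transversal and
elliptic, and if $d\kappa\ne0$ there.

\begin{lemma}\label{lemma-open}
Let $(x_0,\xi_0)$ be a good double point of $w_0$.

{\rm(a)} Every neighborhood of $(x_0,\xi_0)$ contains an elliptic
double point at which $\kappa$ is irrational.

{\rm(b)} If the derivatives of $w$ of orders two to four at a point
$x$ are sufficiently close to those of $w_0$ at $x_0$, then $w$ has a
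good double point $(x,\xi)$ whose cokernel is close to that at
$(x_0,\xi_0)$.
\end{lemma}

\begin{proof}
Part (a) holds since $d\kappa\ne0$. For (b), note that $S$ is a
smooth function of $D^2w(x)$ and $\xi$. By transversality, the
implicit function theorem provides a zero $\xi$ depending
continuously on $D^2w(x)$. The conditions which define a good point
are open conditions on $\xi$ and on the derivatives of $w$ of orders
two to four.
\end{proof}

\section{Approximate Solutions of the Adjoint System}\label{sec-approx}

Throughout this section, $(x_0,\xi_0)$ is an elliptic double point at
which $\kappa$ is irrational. Transversality is not needed. Our goal
is to find $\varphi$, concentrated at this point, for which
$\Div T_\varphi$ is small to any given order.

We begin with a model problem. For $y\in\mathbb R^n$ let
$\eta=-\mathrm i\partial_y$, and define the operators
$$\pi_{\alpha\beta}=\partial_xp_{\alpha\beta}(x_0,\xi_0)\cdot y
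+\partial_\xi p_{\alpha\beta}(x_0,\xi_0)\cdot\eta.$$
They are formally self-adjoint, and
$[\pi_{\alpha\beta},\pi_{\gamma\delta}]=-\mathrm i\{p_{\alpha\beta},p_{\gamma\delta}\}$.
The model operator acts on pairs $h=(h_1,h_2)$ by
$$(\mathcal Dh)_\beta=\pi_{1\beta}h_1+\pi_{2\beta}h_2\quad\text{for }\beta=1,2.$$
By (\ref{2.4}) both $X$ and $Y$ are definite. We choose the bases so
that both are multiples of the identity. After changing the signs of
$m_2$ and $\ell_2$ if necessary, we have
$$X=\kappa\rho I,\qquad Y=\rho I\quad\text{for some }\rho>0.$$

\begin{lemma}\label{lemma-model}
There is a Gaussian $G=\exp(\mathrm i\,y\cdot Zy/2)$, with $Z$
symmetric and $\operatorname{Im}Z$ positive definite, such that
$\mathcal D(G,-\mathrm iG)=0$. Moreover, if $\mathcal P$ denotes the
space of polynomial multiples of $G$, then
$\mathcal D:\mathcal P^2\to\mathcal P^2$ is onto.
\end{lemma}

\begin{proof}
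Set $a_\beta=\pi_{1\beta}-\mathrm i\pi_{2\beta}$. From (\ref{2.3}) we
obtain
$$[a_\beta,a_\delta]=0,\qquad
[a_\beta,a_\delta^*]=2\rho\,(I-\mathrm i\kappa J)_{\beta\delta}.$$
Hence $b_1=a_1-\mathrm ia_2$ and $b_2=a_1+\mathrm ia_2$ satisfy
\begin{equation}\label{3.1}
[b_j,b_k]=0,\qquad[b_j,b_k^*]=\omega_j\delta_{jk},
\end{equation}
where $\omega_1=4\rho(1+\kappa)$ and $\omega_2=4\rho(1-\kappa)$ are
positive. In particular, the $\pi_{\alpha\beta}$ span a
four-dimensional symplectic space of real linear forms in $(y,\eta)$.
Using a Darboux basis of its symplectic complement, we find
$b_3,\ldots,b_n$ such that (\ref{3.1}) holds for $1\le j,k\le n$,
with all $\omega_j>0$.

Every nonzero $b$ in the complex span of the $b_j$ has $[b,b^*]>0$,
and so is not a function of $y$ alone. This span therefore has a
basis of the form $\eta_j-(Zy)_j$. The first relation in (\ref{3.1})
says that $Z$ is symmetric. The second gives $\operatorname{Im}Z>0$,
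since
$$[\eta_j-(Zy)_j,\ \eta_k-(\overline Zy)_k]=2\operatorname{Im}Z_{jk}.$$
The corresponding Gaussian $G$ is annihilated by every $b_j$. On the
polynomial factor of an element of $\mathcal P$, the operators
$b_j^*$ act as multiplication by $n$ independent linear forms, plus
terms which lower the degree. Thus the functions
$(b_1^*)^{k_1}\cdots(b_n^*)^{k_n}G$ are a basis of $\mathcal P$. In
this basis $\mathcal P=\mathbb C[z_1,\ldots,z_n]$, with
$$b_j^*=z_j,\qquad b_j=\omega_j\partial_{z_j}.$$

Now write $h=h_+(1,-\mathrm i)+h_-(1,\mathrm i)$. Then
\begin{align*}
(\mathcal Dh)_1-\mathrm i(\mathcal Dh)_2&=b_1h_++b_2^*h_-,\\
(\mathcal Dh)_1+\mathrm i(\mathcal Dh)_2&=b_2h_++b_1^*h_-.
\end{align*}
The choice $h_+=G$, $h_-=0$ proves the first assertion. To make the
right-hand sides equal to given $r_1,r_2\in\mathcal P$, we first
solve
\begin{equation}\label{3.2}
(b_1b_1^*-b_2b_2^*)h_-=b_1r_2-b_2r_1.
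\end{equation}
This is possible, because the operator on the left multiplies each
monomial by $\omega_1(k_1+1)-\omega_2(k_2+1)$, and
$\omega_1/\omega_2$ is irrational. Equation (\ref{3.2}) states that
$b_2(r_1-b_2^*h_-)=b_1(r_2-b_1^*h_-)$. The Poincar\'e lemma in the
variables $z_1,z_2$ then gives a polynomial $h_+$ with
$b_1h_+=r_1-b_2^*h_-$ and $b_2h_+=r_2-b_1^*h_-$.
\end{proof}

Next we pass from the model to the adjoint system. For
$0<\varepsilon<1$ set
$$\theta_\varepsilon(x)=\cos\big(\varepsilon^{-2}\xi_0\cdot(x-x_0)\big).$$

\begin{lemma}\label{lemma-approx}
Let $\Omega$ be a ball containing $x_0$, and let $k,K\ge0$ be
integers. There are uniformly bounded functions
$\varphi_\varepsilon\in C_c^\infty(\Omega,\mathbb C^n)$ such that, as
$\varepsilon\to0$,
\begin{equation}\label{3.3}
\|\Div T_{\varphi_\varepsilon}\|_{C^k}=O(\varepsilon^K).
\end{equation}
Moreover, there is a constant $\gamma\ne0$ such that for any
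Lipschitz function $F:\Omega\to\mathbb R^n$,
\begin{equation}\label{3.4}
\varepsilon^{-n}\int\theta_\varepsilon\,\varphi_\varepsilon\cdot F
=\gamma\,(m_1-\mathrm im_2)\cdot F(x_0)+O(\varepsilon\|F\|_{C^{0,1}}).
\end{equation}
\end{lemma}

\begin{proof}
Put $x=x_0+\varepsilon y$ and
$\varphi=e^{\mathrm i\xi_0\cdot y/\varepsilon}\psi(y)$. Then
$$(\Div T_\varphi)_j=\mathrm i\varepsilon^{-2}e^{\mathrm i\xi_0\cdot y/\varepsilon}
\sum_{i,l}(\xi_{0,l}+\varepsilon\eta_l)\big(c_i^{jl}(x_0+\varepsilon y)\psi_i\big).$$
By Taylor's formula, the operator acting on $\psi$ in this sum has an
expansion $M_0+\varepsilon M_1+\varepsilon^2M_2+\cdots$. Each $M_s$
is a differential operator with polynomial coefficients, and hence
preserves $\mathcal P^n$. The first two are
$$M_0=P^T,\qquad M_1=(\partial_xP\cdot y+\partial_\xi P\cdot\eta)^T,$$
with $P$ and its derivatives evaluated at $(x_0,\xi_0)$. The kernel
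of $M_0$ is spanned by $m_1,m_2$, and its range consists of the
vectors orthogonal to $\ell_1,\ell_2$. Furthermore
\begin{equation}\label{3.5}
\ell_\beta\cdot M_1(h_1m_1+h_2m_2)=(\mathcal Dh)_\beta.
\end{equation}

We claim that there are $\psi_s\in\mathcal P^n$, with
$\psi_0=(m_1-\mathrm im_2)G$, such that
\begin{equation}\label{3.6}
M_0\psi_s+R_s=0,\qquad R_s:=M_1\psi_{s-1}+\cdots+M_s\psi_0,
\end{equation}
for all $s\ge0$, where $R_0=0$. The case $s=0$ is clear, and
$\ell_\beta\cdot R_1=0$ by (\ref{3.5}) and Lemma \ref{lemma-model}.
Suppose that $\psi_0,\ldots,\psi_{s-1}$ have been chosen and that
$\ell_\beta\cdot R_s=0$ for $\beta=1,2$. Then (\ref{3.6}) has a
solution $\psi_s\in\mathcal P^n$. We are free to add $h_1m_1+h_2m_2$
to it, and this changes $\ell_\beta\cdot R_{s+1}$ by
$(\mathcal Dh)_\beta$. Since $\mathcal D$ is onto, we can arrange
that $\ell_\beta\cdot R_{s+1}=0$. The claim follows by induction.

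Choose $\chi\in C_c^\infty(\Omega)$ equal to one near $x_0$, and set
$$\varphi_\varepsilon(x)=\chi(x)\,e^{\mathrm i\xi_0\cdot y/\varepsilon}
\sum_{s=0}^L\varepsilon^s\psi_s(y).$$
By (\ref{3.6}), all terms in the expansion up to $\varepsilon^L$
cancel. On the support of $\chi$, the remainder and each of its
$y$-derivatives are bounded by $\varepsilon^{L+1}|G|$ times a
polynomial in $|y|$. The terms containing a derivative of $\chi$ are
exponentially small. Since each $x$-derivative costs at most
$\varepsilon^{-2}$, we have
$\|\Div T_{\varphi_\varepsilon}\|_{C^k}=O(\varepsilon^{L-1-2k})$.
This gives (\ref{3.3}) for large $L$.

Finally, up to the stated error, the left-hand side of (\ref{3.4})
equals
$$\frac12(m_1-\mathrm im_2)\cdot F(x_0)
\int\big(1+e^{2\mathrm i\xi_0\cdot y/\varepsilon}\big)G(y)\,dy.$$
The oscillatory part of this integral is $O(\varepsilon)$, and the
Gaussian integral $\gamma=\frac12\int G$ is not zero.
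\end{proof}

We can now state the criterion.

\begin{theorem}\label{thm-criterion}
Let $n\ge3$. Suppose that $w\in C^\infty(\overline B,\mathbb R^{N-n})$
has an elliptic double point over $x_0\in B$ at which $\kappa$ is
irrational. Then for all smooth $f$ outside a meager set, (\ref{1.2})
has no distribution solution in any neighborhood of $x_0$. Moreover,
the conclusion of Theorem \ref{thm-main}\,{\rm(ii)} holds for any
ball $\Omega\subset B$ containing $x_0$.
\end{theorem}

\begin{proof}
Choose $F\in\mathbb R^n$ with $m_1\cdot F\ne0$, and set
$f_\varepsilon=\theta_\varepsilon\sum_lF_lE_l$. By (\ref{2.1}) and
(\ref{3.4}), for small $\varepsilon$ and any fixed $l$ we have
\begin{equation}\label{3.7}
\Big|\int T_{\varphi_\varepsilon}:f_\varepsilon\Big|\ge C^{-1}\varepsilon^n,
\qquad\|f_\varepsilon\|_{C^l}\le C\varepsilon^{-2l}.
\end{equation}

For a small ball $\Omega$ centered at $x_0$ and an integer $k\ge1$,
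let $\mathcal F$ be the set of smooth $f$ such that
$$\Big|\int T_\varphi:f\Big|\le k\|\Div T_\varphi\|_{C^k}
\quad\text{for any }\varphi\in C_c^\infty(\Omega,\mathbb C^n).$$
Distributions are locally of finite order. Hence by (\ref{2.2}),
every $f$ for which (\ref{1.2}) is solvable near $x_0$ lies in one of
countably many such sets. Each $\mathcal F$ is closed, convex, and
symmetric. If it had an interior point, it would contain a
neighborhood of zero, and so for some $l$ and $C$,
$$\Big|\int T_\varphi:f\Big|\le C\|f\|_{C^l}\|\Div T_\varphi\|_{C^k}$$
for all $f$ and $\varphi$. This contradicts (\ref{3.3}) and
(\ref{3.7}) when $K>n+2l$. The first assertion follows.

For the second, choose an integer $M$ with $\sigma(M-2k)>(M+n)/2$,
and set $\tilde g=g+\varepsilon^Mf_\varepsilon$. Let $\tilde u=u+v$
induce $\tilde g$ on $\Omega$, so that
$$\varepsilon^M(f_\varepsilon)_{jl}=\partial_ju\cdot\partial_lv
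+\partial_lu\cdot\partial_jv+\partial_jv\cdot\partial_lv.$$
After a translation, $v$ has mean zero on $\Omega$. Pair this
equation with $T_{\varphi_\varepsilon}$, taking $K=M+n$. By
(\ref{2.2}), (\ref{3.7}), and the Poincar\'e inequality,
$$\varepsilon^{M+n}\le C\varepsilon^{M+n}\|dv\|_{L^2(\Omega)}+C\|dv\|_{L^2(\Omega)}^2,$$
where $C$ is independent of $v$ and $\varepsilon$. Therefore
$\|dv\|_{L^2(\Omega)}$ is at least a fixed multiple of
$\varepsilon^{(M+n)/2}$. On the other hand
$\|\tilde g-g\|_{C^k}\le C\varepsilon^{M-2k}$. By the choice of $M$,
the desired inequality holds for all small $\varepsilon$.
\end{proof}

To end this section, we give an example which will also be used
below. Label the components of $w$ as $w^{jk}=w^{kj}$, $j\ne k$, and
take $E_l=e_l\otimes e_l$. If $w^{jk}=x_jx_k+W^{jk}$ with $W^{jk}$
cubic, then (\ref{2.1}) yields
\begin{equation}\label{3.8}
c_i^{jk}=-\tfrac12\partial_{ii}W^{jk}+O(|x|^2)\quad\text{for }j\ne k.
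\end{equation}
Let $n\ge3$ and $\rho>1$, and suppose that the only nonzero cubic
terms are
\begin{equation}\label{3.9}
W^{23}=-\tfrac13x_1^3+\rho x_1^2x_2,\qquad
W^{13}=\tfrac13x_2^3-\rho x_1x_2^2.
\end{equation}
Then $P(0,\xi)=\operatorname{diag}(\xi)$, so
$\xi_0=(0,0,1,\ldots,1)$ gives a double point over the origin. With
$m_\alpha=\ell_\alpha=e_\alpha$, we have
$$(p_{\alpha\beta})=\begin{pmatrix}\xi_1&(x_1-\rho x_2)\xi_3\\
(\rho x_1-x_2)\xi_3&\xi_2\end{pmatrix}+O(|x|^2).$$
It follows that $X=I$, $Y=\rho I$, and $\kappa=1/\rho$. In
particular, (\ref{1.2}) is not locally solvable at the origin for the
embedding of $\mathbb R^3$ into $\mathbb R^6$ given by
$$u=\Big(x_1,\ x_2,\ x_3,\ x_1x_2,\
x_1x_3+\tfrac13x_2^3-\sqrt2\,x_1x_2^2,\
x_2x_3-\tfrac13x_1^3+\sqrt2\,x_1^2x_2\Big).$$
All sectional curvatures of this embedding equal $-1$ at the origin.

\section{Double Points in Higher Dimensions}\label{sec-high}

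In this section we produce good double points for $n\ge5$. We first
show that any transversal double point becomes good after a suitable
choice of the third and fourth derivatives of $w$.

\begin{lemma}\label{lemma-jets}
Let $w=W_2+W_3+W_4$, where $W_s$ is a homogeneous polynomial of
degree $s$. Suppose that $W_2$ is nondegenerate and has a transversal
double point $(0,\xi_0)$.

{\rm(a)} As $W_3$ varies, $(X,Y)$ takes every value.

{\rm(b)} If $W_3$ is chosen so that the double point is elliptic,
then it is good for all $W_4$ outside an affine hyperplane.
\end{lemma}

\begin{proof}
Set $Q_\alpha=\sum_i(m_\alpha)_ic_i(0)$. We regard $Q_\alpha$ also as
a quadratic form, and write $Q_\alpha(\partial)$ for the
corresponding differential operator. The matrices $Q_1,Q_2$ are
independent, and
$\partial_\xi p_{\alpha\beta}(0,\xi_0)=Q_\alpha\ell_\beta$.

The equation $P(0,\xi_0)\ell_\beta=0$ says that the symmetric part of
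$\ell_\beta\otimes\xi_0$ is annihilated by every $c_i(0)$. It
therefore equals $D^2(\nu_\beta\cdot W_2)$ for some
$\nu_\beta\in\mathbb R^{N-n}$, and $\nu_1,\nu_2$ are independent.
Thus
$$p_{\alpha\beta}(x,\xi_0)=\sum_i(m_\alpha)_i\,c_i(x):D^2(\nu_\beta\cdot W_2).$$
Since $c_i(x):D^2w=0$, this may be rewritten as
\begin{equation}\label{4.1}
p_{\alpha\beta}(x,\xi_0)
=-\sum_i(m_\alpha)_i\,c_i(x):D^2\big(\nu_\beta\cdot(W_3+W_4)\big).
\end{equation}
The linear part of (\ref{4.1}) is
$-Q_\alpha(\partial)(\nu_\beta\cdot W_3)$.

We claim that $W\mapsto(Q_1(\partial)W,Q_2(\partial)W)$ maps cubic
forms onto pairs of linear forms. Its transpose sends linear forms
$(L_1,L_2)$ to $L_1Q_1+L_2Q_2$. Suppose that this vanishes for some
$(L_1,L_2)\ne0$. Then $L_1,L_2$ are independent, since $Q_1,Q_2$ are,
and hence $Q_1=LL_2$ and $Q_2=-LL_1$ for a linear form $L$. The
ranges of both matrices then lie in the span of the coefficient
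vectors of $L,L_1,L_2$. This contradicts the independence of the four
vectors $Q_\alpha\ell_\beta$, and proves the claim.

As $\nu_1\cdot W_3$ and $\nu_2\cdot W_3$ are arbitrary, so are the
four vectors $\partial_xp_{\alpha\beta}(0,\xi_0)$. By transversality,
the sixteen numbers
$\partial_\xi p_{\alpha\beta}\cdot\partial_xp_{\gamma\delta}$ can
then be prescribed at will. This proves (a).

For (b), we compare with the case $W_4=0$. Adding $W_4$ changes $P$
by $O(|x|^2)$. By (\ref{2.5}) and (\ref{4.1}), it changes
$S_{\alpha\beta}$ by
$$q_{\alpha\beta}(x)=-Q_\alpha(\partial)(\nu_\beta\cdot W_4),$$
up to terms vanishing to third order at $(0,\xi_0)$. In particular,
the tangent space of $\{S=0\}$ at this point does not depend on
$W_4$. By transversality it contains a vector of the form
$(e_1,\zeta)$. The derivative of
$\{S_{\alpha\beta},S_{\gamma\delta}\}$ along this vector changes by
$$\partial_\xi p_{\alpha\beta}\cdot\partial_x(\partial_1q_{\gamma\delta})
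-\partial_\xi p_{\gamma\delta}\cdot\partial_x(\partial_1q_{\alpha\beta}).$$
Since $\partial_1W_4$ is an arbitrary cubic, the proof of (a) shows
that these six changes are arbitrary. Now $\kappa$ is a function of
the six brackets with nonzero differential. Its derivative along
$(e_1,\zeta)$ is therefore a nonconstant affine function of $W_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-any}]
Let $W_2$ represent the given second fundamental form. By Lemma
\ref{lemma-jets}, we may choose $w_0=W_2+W_3+W_4$ with a good double
point over the origin. By Lemma \ref{lemma-open}\,(b), there are a
ball $B$ and a $C^4$ neighborhood $\mathcal U$ of $w_0$ such that
each $w\in\mathcal U$ has a good double point over every point of
$B$. By Lemma \ref{lemma-open}\,(a), Theorem \ref{thm-criterion}
applies to $w$ at a dense set of points $x_0\in B$. This gives (ii).
Taking the union of the meager sets over a countable dense set of
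such points, we obtain (i).
\end{proof}

We now turn to the small parameters of \cite{HK}, and again take
$E_l=e_l\otimes e_l$. Let $\bar{\mathbf c}=\{\bar c_i^{jk}\}_{j\ne k}$
be constants, symmetric in $j$ and $k$. We impose the first of the
generic conditions of \cite[Section 4]{HK}, namely
\begin{equation}\label{4.2}
\bar c_i^{jk}\bar c_j^{il}\ne\bar c_i^{jl}\bar c_j^{ik}
\quad\text{for all distinct }i,j,k,l.
\end{equation}
For the proof of rigidity we need several good double points at once.

\begin{theorem}\label{thm-small}
Let $n\ge5$ and assume (\ref{4.2}). For any sufficiently small $t>0$
there are a ball $B$ about the origin and a $C^4$ open set
$\mathcal U\subset C^\infty(\overline B,\mathbb R^{N-n})$ of
nondegenerate embeddings, one of which has parameters
$t\bar{\mathbf c}$ at the origin, such that the following hold for
any $w\in\mathcal U$ and $x\in\overline B$.

{\rm(a)} For each $i$ there is a good double point over $x$ whose
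cokernel contains a vector $m$ with $|m-e_i|<1/(2n)$.

{\rm(b)} The matrix $\sum_ic_i(x)$ is positive definite.

{\rm(c)} The matrices $P(x,\xi^\pm)$ are invertible, where
$\xi^\pm=(\pm1,1,\ldots,1)$.
\end{theorem}

\begin{proof}
We seek an embedding of the form
$$w^{jk}=x_jx_k-t\sum_i\bar c_i^{jk}x_i^2+W_3^{jk}+W_4^{jk}.$$
Its parameters at the origin are $t\bar{\mathbf c}$, and
$$P(0,\xi)=\operatorname{diag}(\xi)+t\,(b_{ij}(\xi)),\qquad
b_{ij}(\xi)=\sum_{k\ne j}\bar c_i^{jk}\xi_k.$$
Consider the pairs of indices $(1,2),(3,4),\ldots,(n-1,n)$, where for
odd $n$ the last two pairs share an index. We will construct one
double point for each pair.\medskip

\textit{Step 1. Transversality.} Fix a pair $(i,j)$. As in \cite{HK},
consider the vectors $a\in\mathbb R^n$ satisfying
\begin{equation}\label{4.3}
a_i=a_j=0,\qquad b_{ij}(a)=b_{ji}(a)=0.
\end{equation}
By (\ref{4.2}) these four equations are independent. Since $n\ge5$,
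they remain so when any one equation $a_k=0$, $k\ne i,j$, is added.
We may therefore fix a solution with $a_k\ne0$ for all $k\ne i,j$.

For $(t,\xi)$ near $(0,a)$, the submatrix of $P(0,\xi)$ obtained by
deleting rows and columns $i,j$ is invertible. Its Schur complement
satisfies
$$(S_{ii},\,S_{jj},\,t^{-1}S_{ij},\,t^{-1}S_{ji})
=(\xi_i,\,\xi_j,\,b_{ij}(\xi),\,b_{ji}(\xi))+O(t),$$
and the left-hand side is smooth up to $t=0$. By the implicit
function theorem it has a zero $\xi(t)$, with $\xi(t)\to a$ as
$t\to0$, at which its $\xi$-derivative has rank four. For small
$t>0$, this is a transversal double point. Its kernel and cokernel
have bases which tend to $e_i,e_j$.\medskip

\textit{Step 2. Ellipticity.} We choose $W_3$ independently of $t$,
following (\ref{3.9}) with $\rho=2$. Put $k=3$ for the pair $(1,2)$,
and $k=1$ for the other pairs. For each pair $(i,j)$, with its vector
$a$, include the terms
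$$a_k^{-1}\big(-\tfrac13x_i^3+2x_i^2x_j\big)\ \text{ in }W_3^{jk},\qquad
a_k^{-1}\big(\tfrac13x_j^3-2x_ix_j^2\big)\ \text{ in }W_3^{ik}.$$
Suppose first that $t=0$. By (\ref{3.8}), to first order in $x$ these
terms affect only $P_{ij}$, $P_{ji}$, $P_{ik}$, and $P_{jk}$. Neither
$\{i,k\}$ nor $\{j,k\}$ is one of our pairs, so the $2\times2$ blocks
of the other pairs are not disturbed. The calculation following
(\ref{3.9}) gives $X=I$ and $Y=2I$ at $(0,a)$. By Step 1, the
brackets at $(0,\xi(t))$ tend to these values as $t\to0$. Hence all
of our double points are elliptic for small $t$.\medskip

\textit{Step 3. Conclusion.} Fix a small $t>0$. By Lemma
\ref{lemma-jets}\,(b), all of these double points are good once $W_4$
avoids finitely many affine hyperplanes. Every index belongs to a
pair, so (a) holds at the origin. So do (b) and (c), since at $t=0$
we have $\sum_ic_i(0)=I$ and $P(0,\xi)=\operatorname{diag}(\xi)$. By
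Lemma \ref{lemma-open}\,(b), the three properties persist on a small
ball and under small $C^4$ perturbations.
\end{proof}

Exactly as in the proof of Theorem \ref{thm-any}, property (a)
implies that this set $\mathcal U$ satisfies (i) and (ii) of Theorem
\ref{thm-main}.

\section{Infinitesimal Rigidity}\label{sec-rigid}

In this section we prove the remaining part of Theorem
\ref{thm-main}. The idea is to add a small oscillation to $w$, and to
test a bending of the perturbed embedding against an approximate
solution belonging to the original one.

\begin{theorem}\label{thm-rigid}
Let $\mathcal U$ be as in Theorem \ref{thm-small}. For all
$w\in\mathcal U$ outside a meager set, every $C^3$ infinitesimal
bending on a connected open subset of $B$ is trivial.
\end{theorem}

\begin{proof}
Write a bending as $v=(v',\phi)$, where $\phi$ takes values in
$\mathbb R^{N-n}$. Below, $\Omega$ runs over the balls with rational
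center and radius whose closures lie in $B$, and $k$ runs over the
positive integers. In each step we discard a meager set.\medskip

\textit{Step 1. Every bending satisfies $c_i:D^2\phi^\mu=0$ for all
$i$ and $\mu$.}\medskip

Fix $\Omega$, $k$, $i$, and $\mu$. Let $\mathcal E$ be the set of
$w\in\mathcal U$ having a bending $v$ on $\Omega$ with
$\|v\|_{C^{2,1}}\le k$, for which the vector
$F=(c_l:D^2\phi^\mu)_{1\le l\le n}$ satisfies
\begin{equation}\label{5.1}
F_i\ge1/k,\qquad F_i\ge|F|/n\quad\text{on }\Omega.
\end{equation}
If the assertion of this step fails for $w$, then by considering
$\pm v$ we see that $w$ lies in one of these countably many sets. By
the Arzel\`a--Ascoli theorem, $\mathcal E$ is closed in $\mathcal U$.
It suffices to show that it has no interior point.

Suppose that $w$ is one. By Theorem \ref{thm-small}\,(a) and Lemma
\ref{lemma-open}\,(a), there is an elliptic double point
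$(x_0,\xi_0)$ with $x_0\in\Omega$ and $\kappa$ irrational, whose
cokernel contains a vector $m$ with $|m-e_i|<1/(2n)$. Set
$$\tilde w=w+\varepsilon^M\theta_\varepsilon e_\mu.$$
For a large fixed $M$, we have $\tilde w\in\mathcal E$ for all small
$\varepsilon$, and $\tilde w\to w$ in $C^4$. Let $v$ be the
corresponding bending of $\tilde u=(x,\tilde w)$, and let $\tilde F$
be its vector in (\ref{5.1}). Then
$$m\cdot\tilde F\ge\tilde F_i-|\tilde F|/(2n)\ge1/(2k).$$
Define $F$ from the same $v$, but with the coefficients $c_l$ of $w$.
The Lipschitz norm of $F$ is bounded independently of $\varepsilon$,
and $F-\tilde F\to0$ uniformly.

Let $T=T_{\varphi_\varepsilon}$ be given by Lemma \ref{lemma-approx}
for $w$, with $K=M+n+1$. Since $T$ is symmetric and $v$ is a bending
of $\tilde u$, we find from (\ref{2.2}) and another integration by
parts that
\begin{align*}
0&=\int\sum_{j,l}T^{jl}\,\partial_j\tilde u\cdot\partial_lv\\
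&=-\int\sum_j(\Div T)_j\,\partial_ju\cdot v
-\varepsilon^M\int\theta_\varepsilon
\big(\Div T\cdot\nabla\phi^\mu+\varphi_\varepsilon\cdot F\big).
\end{align*}
Hence
$\int\theta_\varepsilon\varphi_\varepsilon\cdot F=O(\varepsilon^{n+1})$,
and (\ref{3.4}) gives $(m_1-\mathrm im_2)\cdot F(x_0)\to0$. As $F$ is
real, it follows that $m\cdot F(x_0)\to0$. This is a
contradiction.\medskip

\textit{Step 2. On a ball, every $C^3$ solution of $c_i:D^2h=0$,
$1\le i\le n$, is an affine function of $u$.}\medskip

By Theorem \ref{thm-small}\,(b), $h$ solves an elliptic equation and
is smooth. By (\ref{2.1}) there are unique functions $h_\mu$ with
$$D^2h=\sum_\mu h_\mu D^2w^\mu.$$
We must show that they are constant. The hyperplanes orthogonal to
$\xi^+$ and $\xi^-$ together span $\mathbb R^n$, so we can fix a
basis consisting of vectors from these two hyperplanes. Let $e$ be
one of its members, and let $\xi\in\{\xi^+,\xi^-\}$ be orthogonal to
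$e$. For fixed $\Omega$, $k$, and $\mu$, let $\mathcal E'$ be the set
of $w\in\mathcal U$ having a solution $h$ on $\Omega$ with
$$\|h\|_{C^{3,1}}\le k,\qquad e\cdot\nabla h_\mu\ge1/k.$$
Again $\mathcal E'$ is closed, and it suffices to show that it has no
interior point.

Suppose that $w$ is one. Choose a nonnegative
$\chi\in C_c^\infty(\Omega)$ with $\int\chi=1$. For
$\varphi=e^{\mathrm i\lambda\xi\cdot x}a(x)$, we have
$$\Div\Div T_\varphi=e^{\mathrm i\lambda\xi\cdot x}
\big(-\lambda^2a\cdot P(x,\xi)\xi+\lambda\mathcal L_1a+\mathcal L_2a\big),$$
where $\mathcal L_1,\mathcal L_2$ are differential operators
independent of $\lambda$. Using Theorem \ref{thm-small}\,(c), put
$a_0=\chi(P^T)^{-1}e$. Then $a_0\cdot P\xi=\chi\,e\cdot\xi=0$. Since
$P\xi$ never vanishes, we can solve
$$a_s\cdot P\xi=\mathcal L_1a_{s-1}+\mathcal L_2a_{s-2}\quad\text{for }s\ge1,$$
with $a_{-1}=0$ and each $a_s$ supported in $\operatorname{supp}\chi$.
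For any $M$, a finite sum $a=\sum_s\lambda^{-s}a_s$ thus gives a
bounded family $T=T_\varphi$ such that, as $\lambda\to\infty$,
\begin{equation}\label{5.2}
\Div\Div T=O(\lambda^{-M}),\qquad
\Div T=\mathrm i\lambda\chi e^{\mathrm i\lambda\xi\cdot x}e+O(1).
\end{equation}

Now put $\theta=\cos(\lambda\xi\cdot x)$ and
$\tilde w=w+\lambda^{-M}\theta e_\mu$. Take $M$ so large that
$\tilde w\in\mathcal E'$ for large $\lambda$ and $\tilde w\to w$ in
$C^4$. Let $h$ be the corresponding solution for $\tilde w$. Its
coefficient $h_\mu$ is bounded in $C^{1,1}$, and
$T:D^2h=\lambda^{-M}h_\mu\,T:D^2\theta$. Integrating by parts twice
on each side, we obtain
$$\lambda^M\int h\Div\Div T
=\int\theta\big(h_\mu\Div\Div T+2\Div T\cdot\nabla h_\mu+T:D^2h_\mu\big).$$
By (\ref{5.2}), this implies that
$$\lambda\int\big(1+e^{2\mathrm i\lambda\xi\cdot x}\big)\chi\,e\cdot\nabla h_\mu=O(1).$$
The oscillatory term is bounded, by one more integration by parts.
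The other term is at least $\lambda/k$, which is a
contradiction.\medskip

\textit{Step 3. Every bending is trivial.}\medskip

Let $v$ be a bending on a ball $\Omega$. By Steps 1 and 2, we have
$\phi=Aw+A'x+b$ with constant $A$, $A'$, and $b$. After subtracting a
trivial bending, we may assume that $\phi=Aw$ with $A$ symmetric. The
bending equations then read
$$\partial_jv'_l+\partial_lv'_j+2\,\partial_jw\cdot A\partial_lw=0.$$
Apply $\partial_{22}$, $\partial_{11}$, and $-2\partial_{12}$ to the
equations with indices $11$, $22$, and $12$ respectively, and add.
The terms in $v'$ cancel, and we are left with
\begin{equation}\label{5.3}
\partial_{11}w\cdot A\partial_{22}w-\partial_{12}w\cdot A\partial_{12}w=0
\quad\text{on }\Omega.
\end{equation}

Let $d$ be the dimension of the space of symmetric matrices $A$, and
evaluate (\ref{5.3}) at $d$ fixed distinct points of $\Omega$. This
gives a square linear system for $A$, whose determinant is a
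polynomial in the Hessians of $w$ at these points. The polynomial is
not identically zero, because the matrices $z\otimes z$ span the
symmetric matrices. As the Hessians at distinct points can be varied
independently, the determinant is nonzero for an open dense set of
$w$. For such $w$ we have $A=0$. Then $v'$ is a Killing field of
$\mathbb R^n$, and $v$ is trivial on $\Omega$.

Thus, outside a meager set of $w$, every bending is locally of the
form $Ku+b$. By nondegeneracy, no open piece of the graph lies in an
affine hyperplane. Hence $K$ and $b$ are unique, and so they are
constant on any connected open set.
\end{proof}

Together with Section \ref{sec-high}, this completes the proof of
Theorem \ref{thm-main}.

\begin{remark}
We close by noting that for $n\ge9$ the special cubic terms in
Theorem \ref{thm-small} are not needed for (i) and (ii). Take the
pair $(1,2)$ and $t=0$. At $(0,a)$ we have $X_{12}=Y_{12}$, and the
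five numbers $X_{11}$, $X_{22}$, $Y_{11}$, $Y_{22}$, $X_{12}$ are
linear forms in $a_3,\ldots,a_n$. By (\ref{3.8}), these forms can be
prescribed freely through $W_3$. The solutions of (\ref{4.3}) form a
space of dimension $n-4\ge5$, so for generic $W_3$ the five forms are
independent on it. Hence some solution with $a_3\cdots a_n\ne0$
satisfies (\ref{2.4}). For all small $t>0$ and generic $W_4$, it
gives rise to a good double point. In this sense, nonsolvability is
the typical behavior for small parameters when $n\ge9$.
\end{remark}

\end{document}
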